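# Groups of algebraic automorphisms: Burnside and Kolchin theorems in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an irreducible variety over an algebraically closed field of characteristic zero. We prove that a finitely generated subgroup of $\operatorname{Aut}(X)$ all of whose elements are algebraic is contained in an algebraic subgroup. For affine $X$ we deduce that an arbitrary subgroup consists of algebraic elements if and only if its closure is nested. In particular, every group of unipotent automorphisms has nested unipotent closure and is triangular on an invariant principal open set.

## 1. Introduction

Throughout, $K$ is an algebraically closed field of characteristic zero, possibly countable, and $X$ is an irreducible $K$-variety of dimension $n\ge1$.

An *algebraic subgroup* of $\operatorname{Aut}(X)$ is an algebraic group acting regularly and faithfully on $X$. It need not be affine or connected. An automorphism is *algebraic* if it lies in an algebraic subgroup. A subgroup is *nested* if it is a countable increasing union of algebraic subgroups.

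For affine $X$, the group $\operatorname{Aut}(X)$ is an ind-group, filtered by the sets $\operatorname{Aut}(X)_{\le d}$ of automorphisms $g$ with $\deg g^{\pm1}\le d$ [FK]. An element is algebraic exactly when its iterates have bounded degree. It is *unipotent* if it is the identity or lies in a $\mathbb G_a$-subgroup.

### Previous results

Let $X$ be affine.

* Perepechko [P] proved that connected nested subgroups are closed, and he put nested unipotent subgroups in triangular form. For **uncountable** $K$ he proved that, for a group of unipotent elements, being generated by $\mathbb G_a$-subgroups, being nested and being closed are equivalent [P, Theorem 1.3]. He left open whether the closure of an arbitrary group of unipotent elements is nested [P, Remark 4.5].
* Cantat, Kraft, Regeta and van Santen [CKRS] proved that a **solvable** group generated by an irreducible family containing the identity is algebraic, even for quasi-affine $X$. This extends results of [CRX] and [KZ].
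* Furter and Kraft asked whether a connected ind-group consisting of algebraic elements is nested [FK, Question 9.4.3]. Perepechko and Regeta [PR] proved this for the **full** identity component $\operatorname{Aut}(X)^\circ$ over an uncountable field.
* Belabbas [Be] proved the infinitesimal analogue: a finitely generated **Lie algebra** consisting of locally finite derivations is finite-dimensional. Hence finitely many connected algebraic subgroups generate an algebraic group exactly when the Lie algebra they generate consists of locally finite derivations.

For abstract finitely generated groups of algebraic elements, boundedness was known for torsion groups [BL], [BPZ]. Lonjou, Przytycki and Urech [LPU] proved it for subgroups of the plane Cremona group.

### New results

**Theorem A.** *Let $X$ be any irreducible variety and let $g_1,\dots,g_r\in\operatorname{Aut}(X)$. If every positive word in $g_1,\dots,g_r$ is algebraic, then $\langle g_1,\dots,g_r\rangle$ is contained in an algebraic subgroup of $\operatorname{Aut}(X)$.*

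In particular, a finitely generated group of polynomial automorphisms of $\mathbb A^n$ has bounded degree as soon as each of its cyclic subgroups does.

**Theorem B.** *Let $X$ be affine and let $U\subset\operatorname{Aut}(X)$ be any subgroup consisting of unipotent elements.*

1. *The closure $\overline U$ is nested and consists of unipotent elements.*
2. *There is a nonzero $f\in\mathcal O(X)^U$ such that $\mathcal O(X)_f$ is a polynomial ring $R[x_1,\dots,x_k]$ over $R=\mathcal O(X)^U_f$, and $u^*x_i-x_i\in R[x_1,\dots,x_{i-1}]$ for all $u\in U$ and all $i$. In particular, $U$ is solvable of derived length at most $n$.*
3. *$U$ is generated by $\mathbb G_a$-subgroups $\iff$ $U$ is closed $\iff$ $U$ is nested.*

Part (1) answers Perepechko's question. Part (3) removes the uncountability hypothesis from his theorem. It also follows that the maximal nested unipotent subgroups studied in [P] and [CDR] are maximal among all groups of unipotent elements.

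**Theorem C.** *Let $X$ be affine and let $G\subset\operatorname{Aut}(X)$ be any subgroup. Then $G$ consists of algebraic elements if and only if $\overline G$ is nested. In that case each set $\overline G\cap\operatorname{Aut}(X)_{\le d}$ lies in an algebraic subgroup of $\overline G$.*

This answers the question of Furter and Kraft for all closed subgroups of $\operatorname{Aut}(X)$, connected or not. We do not treat abstract ind-groups or groups of birational maps.

### Method

The difficulty in Theorem A is that the hypothesis concerns only countably many automorphisms and gives no uniform degree bounds. So it does not pass formally to a Zariski closure or to a Lie algebra.

We reduce modulo primes, in the spirit of Bass and Lubotzky [BL]. Modulo $p$, the stabilizer of a point and a tangent frame has index polynomial in $p$, and it acts on $X(\mathbb F_p)$ through a group of derived length at most $n$. A counting argument, phrased with coarse pseudofinite dimension [H], turns polynomial index into finite codimension in a Lie algebra of vector fields.

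The last step goes from a solvable subalgebra of finite codimension to finite dimension. This step also occurs in [Be], where it uses a theorem of Petravchuk. We give a direct proof.

Theorem A is proved in Sections 2–7 and uses only classical results. Section 8 deduces Theorems B and C.

## 2. Families and vector fields

A *family* $\varphi:T\to\operatorname{Aut}(X)$ is a $T$-automorphism of $T\times X$, where $T$ is a reduced $K$-scheme of finite type. Let $\operatorname{Vec}(X)$ be the Lie algebra of $K$-derivations of $\mathcal O_X$. Differentiating the family $\varphi(t)^{-1}\varphi$ at a point $t\in T$ gives a linear map
$$\theta_t:T_tT\to\operatorname{Vec}(X).$$

For affine $T$, flat base change identifies the $\mathcal O_T$-linear derivations of $\mathcal O_{T\times X}$ with $\mathcal O(T)\otimes\operatorname{Vec}(X)$. This has two consequences for every family.

* **(V1)** For $v\in\operatorname{Vec}(X)$, the map $t\mapsto\operatorname{Ad}(\varphi(t))v$ is a morphism into a finite-dimensional subspace. If $\varphi(t)=\mathrm{id}$, its differential at $t$ is $\xi\mapsto[\theta_t\xi,v]$, up to a sign convention. In particular, for an algebraic subgroup $H$, the space $\operatorname{Vec}(X)$ is a union of finite-dimensional rational $H$-modules.
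* **(V2)** For a local vector field $\xi$ on $T$, the map $t\mapsto\theta_t(\xi_t)$ is a morphism into a finite-dimensional subspace. So if $T$ is smooth and $\mathfrak b\subset\operatorname{Vec}(X)$ is a subspace, the condition that $\theta_t$ has rank at least $s$ modulo $\mathfrak b$ is open in $t$.

**Lemma 2.1.** *For every solvable subgroup $P\subset\operatorname{Aut}(X)$ there is a solvable Lie subalgebra $\mathfrak b\subset\operatorname{Vec}(X)$ with the following property. If a family $\varphi$ maps a dense subset of $T$ into one coset $aP$, then $\theta_t(T_tT)\subset\mathfrak b$ for all $t\in T$.*

*Proof.* Call a subset of $\operatorname{Aut}(X)$ closed if its preimage under every family is closed. Points are closed and inversion is continuous. Products and commutators are continuous in each variable separately. Hence the closure $B$ of $P$ is a subgroup, and $B^{(k)}\subset\overline{P^{(k)}}$ for all $k$. Thus $B^{(d)}=1$ for some $d$.

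Let $\mathfrak b$ be the set of vectors $\theta_t\xi$ arising from families $\beta$ with values in $B$ and with $\beta(t)=\mathrm{id}$. Taking products of families shows that $\mathfrak b$ is a subspace. It is $\operatorname{Ad}(B)$-stable, so it is a Lie subalgebra by (V1). For $\varphi$ as in the statement we have $\varphi(T)\subset aB$. Then $\varphi(t)^{-1}\varphi$ takes values in $B$, so $\theta_t(T_tT)\subset\mathfrak b$.

It remains to prove solvability. Let $c_d$ be the iterated commutator in $N=2^d$ variables that defines derived length at most $d$. Let $v_1,\dots,v_N\in\mathfrak b$ come from families $\beta_i:T_i\to B$. The family $c_d(\beta_1,\dots,\beta_N)$ over the reduced scheme $\prod T_i$ is the identity.

Pull it back to $K[\epsilon_1,\dots,\epsilon_N]/(\epsilon_1^2,\dots,\epsilon_N^2)$ along the chosen tangent vectors. It becomes $1\pm\epsilon_1\cdots\epsilon_N\,c_d(v_1,\dots,v_N)$, where $c_d$ now denotes the iterated Lie bracket. So $\mathfrak b^{(d)}=0$. ∎

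For affine $X$ the next lemma follows from [KZ, Theorem A]. We use Ramanujam's theorem [Ra]. It says that a subgroup $G\subset\operatorname{Aut}(X)$ is algebraic if every element is joined to the identity by an irreducible family in $G$, and the injective families in $G$ have bounded dimension.

**Lemma 2.2.** *Let $G$ be generated by connected algebraic subgroups $H_1,\dots,H_r$. If a finite-dimensional $G$-stable subspace $L\subset\operatorname{Vec}(X)$ contains every $\operatorname{Lie}H_i$, then $G$ is algebraic.*

*Proof.* By Ramanujam's theorem it suffices to find a point of some power $X^m$ whose stabilizer in $G$ is trivial.

Let $W_s=(H_1\times\dots\times H_r)^s$, with product map $\varphi_s:W_s\to G$. For $y\in X^m$, the closures of the sets $\varphi_s(W_s)y$ are irreducible and increasing. So they equal $\overline{Gy}$ for large $s$. By the product rule, the maps $\theta_w$ of $\varphi_s$ take values in $L$. Generic smoothness then gives $\dim\overline{Gy}\le\dim L$.

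Choose $m$ and $y$ with $\dim\overline{Gy}$ maximal, and choose $s$ with $\varphi_s(W_s)y$ dense in $\overline{Gy}$. Both properties persist when coordinates are appended to $y$. By noetherianity of $W_s\times W_s$ we may therefore assume that
$$\varphi_s(w)y=\varphi_s(w')y\ \Longrightarrow\ \varphi_s(w)=\varphi_s(w').$$

Let $g\in G$ fix $y$. Take any $x\in X$ and put $z=(y,x)$. The set $\varphi_s(W_s)z$ contains a dense open subset of $\overline{Gz}$. For large $t$, the maps $w\mapsto\varphi_t(w)z$ and $w\mapsto\varphi_t(w)gz$ from the irreducible variety $W_t$ to $\overline{Gz}$ are both dominant. Hence there are $a\in G$ and $w,w'\in W_s$ with
$$az=\varphi_s(w)z,\qquad agz=\varphi_s(w')z.$$
The first $m$ coordinates give $\varphi_s(w)=\varphi_s(w')$. Thus $gz=z$, so $gx=x$. Since $x$ was arbitrary, $g=\mathrm{id}$. ∎

## 3. A finiteness lemma for Lie algebras

**Lemma 3.1.** *Let $L$ be a finitely generated Lie algebra spanned by elements $x$ for which $\operatorname{ad}x$ is locally finite. If $L$ has a solvable subalgebra of finite codimension, then $\dim L<\infty$.*

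*Proof.* *Step 1: every ideal $I$ of finite codimension is finitely generated as a Lie algebra.*

Choose ad-locally finite elements $x_1,\dots,x_m$ that give a basis of $L/I$, and let $E$ be their span. Choose a finite-dimensional $V\subset I$ such that $E+V$ contains generators of $L$ and all $[x_i,x_j]$. The sum of the spaces
$$(\operatorname{ad}x_1)^{a_1}\cdots(\operatorname{ad}x_m)^{a_m}V\qquad(a_1,\dots,a_m\ge0)$$
is finite-dimensional. Let $J\subset I$ be the subalgebra it generates.

We claim that $uv\in J$ for every $v\in V$ and every word $u$ in the $\operatorname{ad}x_i$. Use induction on the length of $u$. Interchanging two adjacent letters changes $uv$ by a term $u'[e+v',u''v]$, where $e\in E$, $v'\in V$, and $u'u''$ is two letters shorter than $u$.

The part involving $e$ lies in $J$ by induction. By the Leibniz rule, the part involving $v'$ is a sum of brackets $[u_1v',u_2v]$ with shorter words $u_1,u_2$, so it also lies in $J$. We may therefore reorder $u$ modulo $J$, which proves the claim.

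Thus $J$ is generated by all the elements $uv$, and so $[E,J]\subset J$. Then $E+J$ is a subalgebra containing generators of $L$. Hence $E+J=L$ and $J=I$.

*Step 2.* Suppose $\dim L=\infty$. By Step 1, the union of a chain of ideals of infinite codimension has infinite codimension. The hypotheses pass to quotients. By Zorn's lemma we may thus assume that every nonzero ideal of $L$ has finite codimension.

Choose a solvable subalgebra $M_0$ of finite codimension with the least possible derived length $d\ge1$. Define inductively
$$M_{k+1}=\{a\in M_k:[L,a]\subset M_k\}.$$
This is the kernel of the action of $M_k$ on $L/M_k$, so it is a subalgebra of finite codimension.

Put $A_k=M_k^{(d-1)}$. By minimality of $d$, every $A_k$ is nonzero. Moreover $A_0$ is abelian and $A_{k+1}\subset A_k$. The Leibniz rule gives $[L,A_{k+1}]\subset A_k$.

Put $N_0=A_0$ and $N_{k+1}=N_k+[L,N_k]$. Then $[A_k,N_k]=0$ by induction. Indeed, for $a\in A_{k+1}$, $y\in L$ and $c\in N_k$,
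$$[a,[y,c]]=[[a,y],c]+[y,[a,c]]=0.$$

The ideal $I=\bigcup_kN_k$ is nonzero, so it has finite codimension. By Step 1 it is generated as a Lie algebra by some $N_k$. Its centralizer $C$ is an ideal containing $A_k\neq0$, so $C$ also has finite codimension.

Now $I\cap C$ is an abelian ideal of finite codimension. By Step 1 it is finite-dimensional. This contradicts $\dim L=\infty$. ∎

## 4. Reduction modulo primes

For an algebraic element $g$, fix an algebraic subgroup containing it, and let $H_g$ be the closure of $\langle g\rangle$ there. This group is commutative.

Let $\Gamma\subset\operatorname{Aut}(X)$ be finitely generated. By spreading out and generic freeness, there are a finitely generated subring $R\subset K$ and a flat separated $R$-scheme $\mathcal X$ of finite type such that:

* $\mathcal X_K=X$, and the action of $\Gamma$ extends to an action on $\mathcal X$ over $R$;
* all fibres are geometrically integral of dimension $n$;
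* there is an affine open set $\operatorname{Spec}A\subset\mathcal X$ meeting every fibre, with $A$ free as an $R$-module;
* there is a section $x\in\mathcal X(R)$ lying in the smooth locus of $\mathcal X/R$.

We call these data a *model*. For a maximal ideal $\mathfrak m\subset R$, the field $\kappa=R/\mathfrak m$ is finite. Write $g_\mathfrak m$ and $\Gamma_\mathfrak m$ for the images of $g$ and $\Gamma$ in $\operatorname{Aut}(\mathcal X_\kappa)$.

The point of the next lemma is that there are no exceptional primes depending on $g$.

**Lemma 4.1.** *If $g\in\Gamma$ is algebraic, then $g_\mathfrak m$ has finite order for every maximal ideal $\mathfrak m\subset R$.*

*Proof.* Fix $a\in A$. We first show that all the rational functions $t^*a$, for $t\in H_g$, are quotients of elements of a single finite-dimensional subspace of $A_K$.

For an irreducible closed set $T\subset H_g$, write the rational function $(t,y)\mapsto a(ty)$ on $T\times X$ as a quotient of two elements of $\mathcal O(T')\otimes A_K$, with $T'\subset T$ affine and open. This gives the assertion for $t$ in a dense open subset of $T$. Noetherian induction gives it for all $t$. Enlarge the subspace so that it has the form $E\otimes_RK$, where $E$ is spanned by finitely many members of an $R$-basis of $A$.

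Let $k\in\mathbb Z$. Since $g^k$ fixes the generic point of $\mathcal X_\kappa$, we can write $(g^k)^*a=u/v$ with $u,v\in A$ and $v\notin\mathfrak mA$. The map of free $R$-modules
$$E\oplus E\to A,\qquad(e_1,e_2)\mapsto ve_1-ue_2$$
is not injective after tensoring with $K$. So its minors of size $2\operatorname{rank}E$ vanish, and it is not injective modulo $\mathfrak m$.

The ring $A/\mathfrak mA$ is a domain and $\bar v\ne0$. Hence a nonzero element $(\bar e_1,\bar e_2)$ of the kernel has $\bar e_2\neq0$. Therefore $(g_\mathfrak m^k)^*\bar a$ is a quotient of two elements of the finite set $E/\mathfrak mE$.

Apply this to finitely many generators $a$ of the $R$-algebra $A$. It shows that there are only finitely many possibilities for $g_\mathfrak m^k$. ∎

We say that $\Gamma$ *has torsion reductions* if, for some model, every $\Gamma_\mathfrak m$ is a torsion group. In that case we fix such a model.

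Let $P_\mathfrak m\subset\Gamma_\mathfrak m$ be the subgroup that fixes the point $x_\mathfrak m$ and acts trivially on its tangent space. Counting points and tangent frames gives
$$[\Gamma_\mathfrak m:P_\mathfrak m]\le|\mathcal X(\kappa)|\cdot|\kappa|^{n^2}.\tag{1}$$

**Lemma 4.2.** *Suppose that $\Gamma_\mathfrak m$ is torsion, and let $p=\operatorname{char}\kappa$.*

1. *Every element of $P_\mathfrak m$ has order a power of $p$.*
2. *If $|\mathcal X(\kappa)|<p^{n+1}$, then the derived subgroup $P_\mathfrak m^{(n)}$ fixes $\mathcal X(\kappa)$ pointwise.*

*Proof.* (1) Let $(O,\mathfrak n)$ be the local ring of $\mathcal X_\kappa$ at $x_\mathfrak m$. Elements of $P_\mathfrak m$ act unipotently on every $O/\mathfrak n^k$. An element of order prime to $p$ therefore acts trivially on all these quotients. It then acts trivially on $O$, and hence on the integral scheme $\mathcal X_\kappa$.

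(2) The image of $P_\mathfrak m$ in the symmetric group of $\mathcal X(\kappa)$ is a finite $p$-group. Its orbits have sizes $p^k$ with $k\le n$.

Suppose a finite $p$-group $Q$ acts transitively on $p^k>1$ points. A point stabilizer lies in a normal subgroup of index $p$. That subgroup contains $[Q,Q]$, and its orbits have size $p^{k-1}$. By induction on $k$, the group $Q^{(k)}$ acts trivially. ∎

**Lemma 4.3.** *If $\Gamma$ has torsion reductions, it has a normal subgroup $\Gamma'$ of finite index such that $H_g$ is connected for every algebraic $g\in\Gamma'$.*

*Proof.* Choose maximal ideals $\mathfrak m_1,\mathfrak m_2$ with different residue characteristics $p_1,p_2$. Let $\Gamma'$ be a normal subgroup of finite index that maps into both $P_{\mathfrak m_1}$ and $P_{\mathfrak m_2}$. Suppose that $g\in\Gamma'$ is algebraic and that $H=H_g$ is disconnected.

Let $\ell$ be a prime dividing $|H/H^\circ|$. The commutative group $H$ has finitely many elements of order $\ell$, so a general point $y\in X$ is fixed by none of them.

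If $gy\in H^\circ y$, then the stabilizer $H_y$ surjects onto $H/H^\circ$. Then $H_y/H_y^\circ$ has an element of order $\ell$. Since $H_y^\circ$ is divisible, $H_y$ also has one. Thus $gy\notin H^\circ y$ for general $y$.

By Rosenlicht's theorem, $K(X)^{H^\circ}$ separates general $H^\circ$-orbits. So $g$ acts on this field nontrivially and with finite order. Hence
$$g^*f=\zeta f$$
for some $f\in K(X)^\times$ and some root of unity $\zeta\ne1$.

Let $O$ be a valuation ring of $K$ dominating $R_{\mathfrak m_i}$, with residue field $k$. Write $f=u/v$ with $u,v\in A_K$. Since $A$ is free, we can rescale $u$ and $v$ by constants so that both lie in $A\otimes_RO$ and have nonzero images in the domain $A\otimes_Rk$. The relation $g^*f=\zeta f$ is unaffected.

Now $f$ is a unit at the generic point of the special fibre of $\mathcal X_O$. Reducing gives $g_{\mathfrak m_i}^*\bar f=\bar\zeta\bar f$ with $\bar f\ne0$. By Lemma 4.2(1), $\bar\zeta$ has $p_i$-power order, so $\bar\zeta=1$. Hence the order of $\zeta$ is a power of $p_i$. This holds for $i=1$ and $i=2$, contradicting $\zeta\ne1$. ∎

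Theorem A will follow from the next criterion, which is proved in Section 7.

**Theorem 4.4.** *Let $\Gamma$ be generated by algebraic elements $g_1,\dots,g_r$ such that the groups $H_i=H_{g_i}$ are connected. If $\Gamma$ has torsion reductions, then $H_1,\dots,H_r$ generate an algebraic subgroup.*

*Proof of Theorem A, assuming Theorem 4.4.* Let $\Gamma=\langle g_1,\dots,g_r\rangle$ and take any model. By Lemma 4.1, every positive word has finite order modulo every $\mathfrak m$. In particular the generators do, so every element of $\Gamma_\mathfrak m$ is the image of a positive word. Thus $\Gamma$ has torsion reductions. Take $\Gamma'$ as in Lemma 4.3.

The group $\Gamma'$ is generated by finitely many positive words. To see this, choose for each $q\in\Gamma/\Gamma'$ positive words $t_q$ and $u_q$ representing $q$ and $q^{-1}$, with $t_1$ empty. The Schreier generators of $\Gamma'$ are
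$$t_qg_it_{q'}^{-1}=(t_qg_iu_{q'})(t_{q'}u_{q'})^{-1},\qquad q'=qg_i,$$
and both words in parentheses are positive and lie in $\Gamma'$.

By Theorem 4.4, $\Gamma'$ lies in an algebraic subgroup $G'$. We may assume that $\Gamma'$ is dense in $G'$. For $\gamma\in\Gamma$, the set
$$\{(a,b)\in G'\times G':\gamma a\gamma^{-1}=b\}$$
is a closed subgroup. Both of its projections are injective, with closed image containing $\Gamma'$. So both are isomorphisms onto $G'$.

Thus $\Gamma$ normalizes $G'$ and acts on it by algebraic automorphisms. The group $\Gamma G'$ is a finite union of cosets of $G'$, and it is therefore an algebraic subgroup. ∎

## 5. Reductions of large order

The height count in the next lemma is a classical device from the study of Artin's primitive root problem.

**Lemma 5.1.** *Let $R\subset K$ be a finitely generated ring. For $l=1,\dots,m$, let $Q_l$ be $\mathbb G_{m,R}$ or a projective abelian scheme over $R$, and let $q_l\in Q_l(R)$ have infinite order. Then for arbitrarily large primes $p$ there is a homomorphism $R\to\mathbb F_p$ under which every $q_l$ has order at least $p^{1/4}$.*

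*Proof.* Write the groups additively. After inverting an integer $N$, the ring $R$ is finite over a polynomial subring $\mathbb Z[1/N][t_1,\dots,t_e]$. The homomorphisms $\tau:R\to\overline{\mathbb Q}$ with all $\tau(t_i)\in\mathbb Z$ are Zariski dense in $\operatorname{Spec}R$. Each takes values in $\mathcal O_k[1/N]$ for a number field $k$ of degree at most some $D$ independent of $\tau$.

Fix two different primes $\ell_1,\ell_2$ not dividing $N$. The prime-to-$\ell_i$ torsion of $Q_{l,\tau}(k)$ injects into the group of points over a residue field with at most $\ell_i^D$ elements. That group has bounded size. Hence a single integer $M\ge1$ kills the torsion of all the groups $Q_{l,\tau}(k)$.

Choose $\tau$ outside the proper closed subset where some $Mq_l$ vanishes. Then each $\tau(q_l)$ has infinite order.

For $a\ge1$, the point $a\tau(q_l)$ is nonzero and has logarithmic height $O(a^2)$ in a fixed projective embedding. It therefore reduces to zero at only $O(a^2)$ primes of $k$. This follows from the product formula, applied to a nonzero $2\times2$ minor of the coordinates of this point and of the origin.

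So there are $O(T^{3/4})$ primes at which some $\tau(q_l)$ has order at most $T^{1/4}$. By the prime ideal theorem, the number of degree-one primes of $k$ with norm in $(T/2,T]$ is asymptotic to $T/(2\log T)$. For large $T$, reduction at one of these primes has the required property. ∎

## 6. Counting points of cyclic groups on subvarieties

In this section $K$ is countable and $R\subset K$ is a given finitely generated subring.

Up to isomorphism there are countably many pairs $(Q,q)$ in which $Q$ is $\mathbb G_a$, $\mathbb G_m$ or an abelian variety over $K$, and $q\in Q(K)$ has infinite order. Enumerate them.

Write $K=\bigcup R_j$ with finitely generated rings $R\subset R_1\subset R_2\subset\cdots$, chosen so that the first $j$ pairs spread out over $R_j$. For those pairs with $Q=\mathbb G_a$, require also that $q\in R_j^\times$. Lemma 5.1 gives homomorphisms $\sigma_j:R_j\to\mathbb F_{p_j}$, with $p_j\to\infty$, such that for every pair
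$$\operatorname{ord}\sigma_j(q)\ge p_j^{1/4}\quad\text{for all large }j.\tag{2}$$

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, and form the ultraproducts
$$F=\prod\nolimits_{\mathcal U}\mathbb F_{p_j}\ \subset\ \Omega=\prod\nolimits_{\mathcal U}\overline{\mathbb F}_{p_j}.$$
The field $\Omega$ is algebraically closed of characteristic zero. The maps $\sigma_j$ define a ring homomorphism $K\to F$, which is an embedding because $K$ is a field.

A $K$-variety $Y$ has reductions $Y_j$ over $\mathbb F_{p_j}$ for large $j$, and
$$Y(F)=\prod\nolimits_{\mathcal U}Y_j(\mathbb F_{p_j}),\qquad Y(\Omega)=\prod\nolimits_{\mathcal U}Y_j(\overline{\mathbb F}_{p_j}).$$
These identifications are compatible with morphisms. By Łoś's theorem, every constructible subset of $Y_\Omega$ is an ultraproduct of subsets of the $Y_j(\overline{\mathbb F}_{p_j})$.

For an ultraproduct $S=\prod_{\mathcal U}S_j$ of finite sets, put
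$$\delta(S)=\lim_{\mathcal U}\frac{\log|S_j|}{\log p_j},\qquad\delta(\emptyset)=-\infty.$$
All sets used below have $\delta<\infty$. The function $\delta$ is monotone, and it satisfies
$$\delta(S\cup S')=\max(\delta(S),\delta(S')),\qquad\delta(S\times S')=\delta(S)+\delta(S').$$
If $f:S\to S'$ is an ultraproduct of maps and $S\neq\emptyset$, then some fibre $S_0$ of $f$ satisfies
$$\delta(S)\le\delta(S')+\delta(S_0).\tag{3}$$
Indeed, take a largest fibre for each $j$.

Fix an integer $h\ge1$ and put $\varepsilon=2^{-h-2}$. A *cyclic pair* $(H,g)$ consists of a connected commutative algebraic $K$-group $H$ of dimension at most $h$ and an element $g\in H(K)$ that generates a dense subgroup. Put
$$C(H,g)=\prod\nolimits_{\mathcal U}\langle\sigma_j(g)\rangle\subset H(F).$$

**Lemma 6.1.** *Let $(H,g)$ be a cyclic pair and let $C=C(H,g)$. Every closed subset $Z\subsetneq H_\Omega$ satisfies $\delta(C\cap Z)\le\delta(C)-\varepsilon$.*

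*Proof.* We may assume that $H\neq0$.

*Subgroups.* Let $H'\subsetneq H_\Omega$ be a closed subgroup. By Chevalley's structure theorem, $H'$ lies in the kernel of a surjective homomorphism $\chi'$ from $H_\Omega$ onto $\mathbb G_a$, $\mathbb G_m$ or a nonzero abelian variety. We check that $\ker\chi'$ is defined over $K$.

Suppose the target is $\mathbb G_a$. We have $\operatorname{Hom}(H_\Omega,\mathbb G_a)=\operatorname{Hom}(H,\mathbb G_a)\otimes_K\Omega$. The space $\operatorname{Hom}(H,\mathbb G_a)$ has dimension at most one, because evaluation at $g$ is injective. So $\chi'$ is a scalar multiple of a $K$-homomorphism.

In the other cases $\chi'$ factors through $(H/V)_\Omega$, where $V$ is the maximal unipotent subgroup of $H$. The group $H/V$ is semiabelian. Every closed subgroup of $(H/V)_\Omega$ is the closure of its torsion points, and these points are $K$-rational. So $\ker\chi'$ is again defined over $K$.

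Thus $H'\subset\ker\chi_\Omega$ for a surjective $K$-homomorphism $\chi:H\to Q$, where $Q$ is of one of the three types. The element $\chi(g)$ generates a dense subgroup of $Q$, so it has infinite order. By (2),
$$\delta(C\cap H')\le\delta(C)-\tfrac14.\tag{4}$$

*Subvarieties.* We prove by induction on $d=\dim Z$ that
$$\delta(C\cap Z)\le\delta(C)-2^{-d-2}.$$
For $d=0$ this follows from (4) with $H'=0$. Let $d\geq1$. We may assume that $Z$ is irreducible and that $S=C\cap Z$ is nonempty. The stabilizer $H'=\{c:Z+c=Z\}$ is a proper closed subgroup of $H_\Omega$.

Split $S\times S$ according to the difference $c\in C$ of the two entries. By (4), the pairs with $c\in H'$ form a set with $\delta\le\delta(S)+\delta(C)-\frac14$. For a fixed $c\notin H'$, the pairs with difference $c$ inject into $C\cap Z\cap(Z+c)$, and $\dim(Z\cap(Z+c))<d$. By (3) and induction,
$$2\delta(S)\le\max\left\{\delta(S)+\delta(C)-\tfrac14,\ \ 2\delta(C)-2^{-d-1}\right\}.$$
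Either alternative gives the required bound. ∎

It is essential that the constant in the next lemma does not depend on the number of factors.

**Lemma 6.2.** *Let $(H^{(k)},g^{(k)})$, for $1\le k\le s$, be cyclic pairs. Put $W=\prod_kH^{(k)}$ and $C=\prod_kC(H^{(k)},g^{(k)})$. If $c\in\mathbb Z$ and $Z\subset W_\Omega$ is closed with $\dim Z\le\dim W-c$, then*
$$\delta(C\cap Z)\le\delta(C)-\varepsilon c/h.$$

*Proof.* Use induction on $s$, with the convention $\dim\emptyset=-\infty$. The case $s=0$ is trivial. Write $W=W'\times H^{(s)}$ and correspondingly $C=C'\times C''$.

Let $Z_1\subset W'_\Omega$ be the closed set over which the fibre of $Z$ is all of $H^{(s)}_\Omega$. Let $Z_2$ be the closure of the projection of $Z$ to $W'_\Omega$. Then
$$\dim Z_1\le\dim W'-c,\qquad\dim Z_2\le\dim W'-(c-h).$$

By induction, the part of $C\cap Z$ over $Z_1$ has $\delta\le\delta(C')-\varepsilon c/h+\delta(C'')$.

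Over $Z_2\setminus Z_1$, the fibres of $Z$ are proper closed subsets of $H^{(s)}_\Omega$. By (3), induction and Lemma 6.1, this part of $C\cap Z$ has
$$\delta\le\delta(C')-\varepsilon(c-h)/h+\delta(C'')-\varepsilon.$$
Both bounds equal $\delta(C)-\varepsilon c/h$. ∎

## 7. Proof of Theorem 4.4

**Step 1: the Lie algebra.** Put
$$L=\sum_{\gamma\in\Gamma}\ \sum_{i=1}^r\operatorname{Ad}(\gamma)\operatorname{Lie}H_i\ \subset\ \operatorname{Vec}(X).$$
Each $H_i$ is connected and contains $\langle g_i\rangle$ as a dense subgroup. By (V1), for a subspace of $\operatorname{Vec}(X)$, stability under $\langle g_i\rangle$, under $H_i$ and under $\operatorname{ad}\operatorname{Lie}H_i$ are therefore equivalent.

It follows that $L$ is stable under every $H_i$ and is a Lie subalgebra. It also follows that the subalgebra generated by the $\operatorname{Lie}H_i$ is $\Gamma$-stable, and hence equals $L$. So $L$ is finitely generated. By (V1) it is spanned by ad-locally finite elements.

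By Lemma 2.2 it suffices to prove that $\dim L<\infty$. The model, the groups $H_i$, their points $g_i$ and their actions are all defined over a countable algebraically closed subfield of $K$. The hypotheses hold over that subfield, and the Lie algebra generated by the $\operatorname{Lie}H_i$ commutes with field extension.

So we may assume that $K$ is countable. We use the notation of Section 6, where $R$ is the base ring of the model and $h\ge\max_i\dim H_i$.

**Step 2: a solvable group over $\Omega$.** The ideal $\mathfrak m_j=R\cap\ker\sigma_j$ is maximal, with residue field $\mathbb F_{p_j}$. Let $X_j$ be the fibre over it, and write $\Gamma_j=\Gamma_{\mathfrak m_j}$ and $P_j=P_{\mathfrak m_j}$.

The $X_j$ are $n$-dimensional fibres of one scheme of finite type, so $|X_j(\mathbb F_{p_j})|=O(p_j^n)$. For large $j$ this number is less than $p_j^{n+1}$. Then Lemma 4.2(2) applies, and (1) gives
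$$[\Gamma_j:P_j]\le p_j^{\,b},\qquad b=n^2+n+1.\tag{5}$$

The group $\prod_{\mathcal U}P_j$ acts on the set $X(\Omega)$. Let $P\subset\operatorname{Aut}(X_\Omega)$ be the subgroup of automorphisms that act on $X(\Omega)$ as some element of $\prod_{\mathcal U}P_j$.

By Lemma 4.2(2), $P^{(n)}$ fixes $X(F)$ pointwise. This set contains $X(K)$, which is dense in $X_\Omega$. Thus $P^{(n)}=1$. Let $\mathfrak b\subset\operatorname{Vec}(X_\Omega)$ be the solvable Lie algebra attached to $P$ by Lemma 2.1, applied over $\Omega$.

**Step 3: $L_\Omega\cap\mathfrak b$ has codimension at most $hb/\varepsilon$ in $L_\Omega=L\otimes_K\Omega$.**

Suppose the codimension is at least $s$. By the definition of $L$, there are vectors $v_1,\dots,v_s$, linearly independent modulo $\mathfrak b$, such that
$$v_k\in\operatorname{Lie}H^{(k)},\qquad H^{(k)}=\gamma_kH_{i_k}\gamma_k^{-1},\qquad\gamma_k\in\Gamma.$$
Put $g^{(k)}=\gamma_kg_{i_k}\gamma_k^{-1}\in\Gamma$. Then each $(H^{(k)},g^{(k)})$ is a cyclic pair. Define $W$ and $C=\prod_{\mathcal U}C_j$ as in Lemma 6.2, and let $\varphi:W_\Omega\to\operatorname{Aut}(X_\Omega)$ be the product map.

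Let $W^*\subset W_\Omega$ be the set where $\theta_w$ has rank at least $s$ modulo $\mathfrak b$. It is open by (V2), and it contains the identity. Lemma 6.2 with $c=1$ gives $\delta(C\setminus W^*)<\delta(C)$. Hence
$$\delta(C\cap W^*)=\delta(C).$$

For large $j$, the action of $H^{(k)}$ on $X$ reduces to an action on $X_j$. In this action the point $\sigma_j(g^{(k)})$ acts as the image of $g^{(k)}$ in $\Gamma_j$. So the product map reduces to a map $\varphi_j:C_j\to\Gamma_j$. For $w=(w_j)\in C$, the automorphism $\varphi(w)$ acts on $X(\Omega)$ as the element $(\varphi_j(w_j))$ of $\prod_{\mathcal U}\Gamma_j$.

Apply (3) and (5) to the induced map
$$C\cap W^*\longrightarrow\prod\nolimits_{\mathcal U}\Gamma_j/P_j.$$
We obtain a nonempty fibre $S\subset C\cap W^*$ with
$$\delta(S)\ge\delta(C)-b.\tag{6}$$
By the definition of $P$, we have $\varphi(w)^{-1}\varphi(w')\in P$ for all $w,w'\in S$.

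Let $Z$ be the Zariski closure of $S$ in $W_\Omega$, with its reduced structure. Lemma 2.1, applied to $\varphi|_Z$, gives $\theta_z(T_zZ)\subset\mathfrak b$ for all $z\in Z$. For $z\in S\subset W^*$ this forces $\dim T_zZ\le\dim W-s$. Every component of $Z$ meets $S$, so $\dim Z\le\dim W-s$. By Lemma 6.2,
$$\delta(S)\le\delta(C\cap Z)\le\delta(C)-\varepsilon s/h.$$
Together with (6), this gives $s\le hb/\varepsilon$.

**Step 4: conclusion.** The Lie algebra $L_\Omega$ is finitely generated and spanned by ad-locally finite elements. By Step 3 it has a solvable subalgebra of finite codimension. Lemma 3.1 gives $\dim L<\infty$. This proves Theorem 4.4, and hence Theorem A. ∎

## 8. Arbitrary subgroups for affine $X$

Now let $X$ be affine. A subset of $\operatorname{Aut}(X)$ is *bounded* if it lies in some $\operatorname{Aut}(X)_{\le d}$. Products and inverses of bounded sets are bounded. The algebraic subgroups are exactly the closed bounded subgroups, and they are linear [FK].

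### Proof of Theorem B

We use the following results of [P, Propositions 3.5, 3.10 and 5.2]. If $\mathfrak u$ is a Lie algebra consisting of locally nilpotent derivations of $\mathcal O(X)$, then $\exp\mathfrak u$ is a nested unipotent subgroup. Every nested unipotent subgroup is closed and has the triangular form described in Theorem B(2).

For a finite set $\Sigma\subset U$, the group $U_\Sigma=\overline{\langle\Sigma\rangle}$ is algebraic by Theorem A. Its unipotent elements form a closed subset containing $\langle\Sigma\rangle$. So $U_\Sigma$ is unipotent.

The groups $U_\Sigma$ form a directed system. Hence $\mathfrak u=\bigcup_\Sigma\operatorname{Lie}U_\Sigma$ is a Lie algebra of locally nilpotent derivations, and
$$U\subset\bigcup\nolimits_\Sigma U_\Sigma=\exp\mathfrak u\subset\overline U.$$
The middle group is nested and closed, so it equals $\overline U$. This proves (1). Part (2) follows, because $U$ and $\overline U$ have the same invariants.

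For (3), suppose that $U$ is generated by $\mathbb G_a$-subgroups. A finite set $\Sigma\subset U$ lies in a subgroup $V\subset U$ generated by finitely many of them. Choose a nontrivial element in each, and call the resulting set $\Sigma'$. Then $V\subset U_{\Sigma'}$.

Being generated by connected closed subgroups of the algebraic group $U_{\Sigma'}$, the group $V$ is closed. So $U_\Sigma\subset V\subset U$ for every $\Sigma$, and therefore $U=\overline U$.

If $U$ is closed, it is nested by (1). If $U$ is nested, it is a union of unipotent algebraic groups, and so it is generated by $\mathbb G_a$-subgroups. ∎

### Proof of Theorem C

We need two further known facts.

**(S)** *In a closed connected solvable subgroup $B\subset\operatorname{Aut}(X)$, every bounded subset generates a bounded subgroup.*

Such a subset lies in an irreducible closed bounded subset of $B$ containing the identity [CKRS, Lemma 2.1]. A solvable group generated by a set of this kind is algebraic [CKRS, Theorem A].

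**(J)** *There is a constant $J$ such that every finite subgroup $\Phi\subset\operatorname{Aut}(X)$ has a subgroup of index at most $J$ and derived length at most $3$.*

This is a consequence of the work of Prokhorov and Shramov, and we recall the deduction. The maximal rationally connected fibration gives an exact sequence
$$1\to\Phi_1\to\Phi\to\Phi_2\to1.$$
Here $\Phi_1$ lies in the birational group of the geometric generic fibre, which is rationally connected. The group $\Phi_2$ lies in the birational group of the base, which is not uniruled. In both birational groups, finite subgroups have abelian subgroups of bounded index, by [PS1], [PS2] and [Bi].

By the Chermak–Delgado theorem [I, Theorem 1.41], $\Phi_1$ has a characteristic abelian subgroup $\Phi_0$ of bounded index. Consider the elements of $\Phi$ that centralize $\Phi_1/\Phi_0$ and map into a fixed abelian subgroup of bounded index in $\Phi_2$. They form a subgroup of bounded index whose second derived subgroup lies in $\Phi_0$. This gives (J).

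We now prove Theorem C. If $\overline G$ is nested, all elements of $G$ are algebraic. Conversely, suppose that all elements of $G$ are algebraic.

By Theorem A, the closures $G_\alpha$ of the finitely generated subgroups of $G$ are algebraic. They form a directed system. Replacing $G$ by their union does not change $\overline G$, so we may assume that $G=\bigcup G_\alpha$.

**Step 1: $G=G_\alpha N$ for some $\alpha$ and some solvable normal subgroup $N\subset G$.**

Let $\mathfrak s_\alpha$ be the quotient of $\operatorname{Lie}G_\alpha$ by its radical. A torus acting faithfully on $X$ has dimension at most $n$. So the $\mathfrak s_\alpha$ have bounded rank, and hence bounded dimension. Choose $\alpha_0$ for which this dimension is maximal, and from now on consider only $\alpha\ge\alpha_0$.

A Levi subalgebra $\mathfrak s$ of $\operatorname{Lie}G_{\alpha_0}$ maps isomorphically onto each $\mathfrak s_\alpha$. For $\beta\ge\alpha$, the map $\operatorname{Lie}G_\alpha\to\mathfrak s_\beta$ is therefore surjective, and so it kills the radical. Consequently the adjoint actions on the $\mathfrak s_\alpha$ are compatible, and they define a homomorphism
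$$\rho:G\to\operatorname{Aut}(\mathfrak s).$$
The image $\rho(G_{\alpha_0})$ contains $\operatorname{Aut}(\mathfrak s)^\circ$, which has finite index in $\operatorname{Aut}(\mathfrak s)$.

Let $N_1=\ker\rho$. The identity component of the algebraic group $N_1\cap G_\alpha$ is solvable. Its commutator subgroup is unipotent, so its derived length is at most $n+1$ by Theorem B(2).

Every linear algebraic group has a finite subgroup meeting all its components [BS, Lemme 5.11]. By (J), the group $N_1\cap G_\alpha$ therefore has a subgroup of index at most $J$ and derived length at most $n+4$. The action on cosets gives a homomorphism
$$\psi_\alpha:N_1\cap G_\alpha\to\operatorname{Sym}(J)$$
whose kernel has derived length at most $n+4$.

Take the pointwise limit $\psi:N_1\to\operatorname{Sym}(J)$ along an ultrafilter containing all tails of the directed set. Every finite subset of $\ker\psi$ lies in some $\ker\psi_\alpha$. So $\ker\psi$ has derived length at most $n+4$.

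Thus $N_1$ is virtually solvable. Its largest solvable normal subgroup $N$ has finite index in $N_1$ and is normal in $G$. The group $G_{\alpha_0}N$ has finite index in $G$, so $G=G_\alpha N$ for large $\alpha$. Fix such an $\alpha$.

**Step 2: the closure.** The group $\overline N$ is solvable. Its identity component $B$ is open and closed in $\overline N$ [FK, Proposition 2.2.1], and it is normalized by $G$. Hence $\overline N=NB$, and each bounded subset of $\overline N$ meets only finitely many cosets of $B$. Consider the group
$$M=GB=G_\alpha\overline N,\qquad G\subset M\subset\overline G.$$

Fix $d$ and put $\Sigma_d=M\cap\operatorname{Aut}(X)_{\le d}$. The set $\Sigma'=G_\alpha\Sigma_d\cap\overline N$ is bounded, and $\Sigma_d\subset G_\alpha\Sigma'$. Next, $\Sigma'\subset\bigcup_i\nu_i\Sigma''$ for finitely many $\nu_i\in N$ and a bounded set $\Sigma''\subset B$. Choose $G_\beta$ containing $G_\alpha$ and all the $\nu_i$.

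The union of the $G_\beta$-conjugates of $\Sigma''$ is a bounded subset of $B$. By (S), the closure $D$ of the group it generates is an algebraic subgroup of $B$. It is normalized by $G_\beta$, so $G_\beta D$ is an algebraic subgroup, and
$$\Sigma_d\subset G_\beta D\subset M.$$

Therefore $\Sigma_d=G_\beta D\cap\operatorname{Aut}(X)_{\le d}$ is closed. This holds for every $d$, so $M$ is closed and $M=\overline G$.

The groups $\overline{\langle\Sigma_d\rangle}$ are algebraic and increasing, and they contain $\overline G\cap\operatorname{Aut}(X)_{\le d}$. Their union is $\overline G$. ∎

## References

[BL] H. Bass, A. Lubotzky, *Automorphisms of groups and of schemes of finite type*, Israel J. Math. 44 (1983).

[Be] M. A. Belabbas, *Rigidity for Lie algebras of locally finite derivations*, arXiv:2608.12567.

[BPZ] O. Bezushchak, A. Petravchuk, E. Zelmanov, *Automorphisms and derivations of affine commutative and PI-algebras*, Trans. Amer. Math. Soc. 377 (2024).

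[Bi] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).

[BS] A. Borel, J.-P. Serre, *Théorèmes de finitude en cohomologie galoisienne*, Comment. Math. Helv. 39 (1964).

[CKRS] S. Cantat, H. Kraft, A. Regeta, I. van Santen, *Solvable automorphism groups of varieties*, arXiv:2605.13515.

[CRX] S. Cantat, A. Regeta, J. Xie, *Families of commuting automorphisms, and a characterization of the affine space*, arXiv:1912.01567.

[CDR] M. Chitayat, D. Daigle, A. Regeta, *Borel subgroups of the automorphism group of an affine variety*, arXiv:2610.06664.

[FK] J.-P. Furter, H. Kraft, *On the geometry of the automorphism groups of affine varieties*, arXiv:1809.04175.

[H] E. Hrushovski, *On pseudo-finite dimensions*, Notre Dame J. Form. Log. 54 (2013).

[I] I. M. Isaacs, *Finite Group Theory*, Amer. Math. Soc., 2008.

[KZ] H. Kraft, M. Zaidenberg, *Algebraically generated groups and their Lie algebras*, arXiv:2203.11356.

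[LPU] A. Lonjou, P. Przytycki, C. Urech, *Finitely generated subgroups of algebraic elements of plane Cremona groups are bounded*, arXiv:2307.01334.

[P] A. Perepechko, *Structure of connected nested automorphism groups*, arXiv:2312.08359.

[PR] A. Perepechko, A. Regeta, *Automorphism groups of affine varieties consisting of algebraic elements*, arXiv:2203.08950.

[PS1] Yu. Prokhorov, C. Shramov, *Jordan property for groups of birational selfmaps*, Compos. Math. 150 (2014).

[PS2] Yu. Prokhorov, C. Shramov, *Jordan property for Cremona groups*, Amer. J. Math. 138 (2016).

[Ra] C. P. Ramanujam, *A note on automorphism groups of algebraic varieties*, Math. Ann. 156 (1964).
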